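\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\aut}{{\rm Aut}}
\newcommand{\bs}{{\rm BS}}
\newcommand{\bg}{{\rm BG}}
\newcommand{\hig}{{\rm Hig}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\In}{{\rm In}}
\newcommand{\St}{{\rm St}}
\newcommand{\prob}{{\rm Prob}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Rigidity of the Higman and Baumslag-Gersten groups]{Measure equivalence rigidity of Higman's group and the Baumslag-Gersten group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Higman's group on four generators is shown to be superrigid for measure equivalence. In particular, a torsion-free countable group which is measure equivalent to it is isomorphic to it. The Baumslag-Gersten group, which has two generators and one relator, is also shown to be superrigid. Both proofs rest on the invariance of the modular cocycles of Baumslag-Solitar subgroups.
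\end{abstract}

\maketitle


\section{Introduction}\label{sec-int}

A basic problem of measured group theory is to determine how much of a countable group is remembered by the orbits of its probability-measure-preserving actions. Gromov \cite{gromov} formulated it through the following relation.

\begin{defn}
Let $\Gamma$ and $\Delta$ be countable groups. A {\it $(\Gamma, \Delta)$-coupling} is a non-zero standard $\sigma$-finite measure space $(\Sigma, m)$ with a measure-preserving action of $\Gamma\times \Delta$ such that each factor acts freely with a fundamental domain of finite measure. The two groups are {\it measure equivalent (ME)} if a coupling exists. The group $\Gamma$ is {\it ME superrigid} if every countable group ME to $\Gamma$ is commensurable with $\Gamma$ up to finite kernels.
\end{defn}

Most mapping class groups \cite{kida-mcg}, certain amalgamated free products \cite{kida-ama} and the groups $\Out(F_N)$ with $N\geq 3$ \cite{gh} are ME superrigid. The Baumslag-Solitar groups
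\[\bs(p, q)=\langle\, a, t\mid ta^pt^{-1}=a^q\,\rangle\]
are far from being so. Those with $p=1$ are amenable and hence ME to $\Z$ \cite{ow}, and those with $2\leq |p|<|q|$ are all ME to each other \cite{gpttw}. Kida \cite[Theorem 7.3]{kida-bs} nevertheless found something that no coupling of non-amenable Baumslag-Solitar groups can change. The modular homomorphism, given by $a\mapsto 1$ and $t\mapsto |q/p|$, is preserved up to a coboundary, because it can be read off from the commensurated subgroup $\langle a\rangle$. We show that this principle leads to superrigidity when Baumslag-Solitar groups, amenable or not, are glued so that the letter $a$ of each is the letter $t$ of the next.

The best known group of this kind is Higman's group \cite{higman}
\[\hig =\langle\, x_1, x_2, x_3, x_4\mid x_ix_{i+1}x_i^{-1}=x_{i+1}^2\ \ (i\in \Z/4\Z)\,\rangle,\]
which is infinite and has no proper subgroup of finite index. Horbez and Huang \cite{hh} prove that the analogous groups on $k\geq 5$ generators are ME superrigid, for arbitrary Baumslag-Solitar relations with $|p|\neq |q|$. Their proof uses an acylindrical action on a ${\rm CAT}(-1)$ complex. For $k=4$ the corresponding complex contains flats \cite{martin}, and the case of $\hig$ itself has remained open. Our first theorem settles it. By a {\it Higman group} we mean in this paper a group
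\begin{equation}\label{eq-hig}
\Gamma =\langle\, x_1, x_2, x_3, x_4\mid x_ix_{i+1}^{p_i}x_i^{-1}=x_{i+1}^{q_i}\ \ (i\in \Z/4\Z)\,\rangle,\qquad 1\leq p_i<q_i.
\end{equation}
Let $R$ be the group of those automorphisms of $\Gamma$ which have the form $x_i\mapsto x_{i+r}$ with $r\in \Z/4\Z$, and put $\hat{\Gamma}=\Gamma\rtimes R$.

\begin{thm}\label{thm-hig}
Let $\Gamma$ be a Higman group, $\Delta$ a countable group and $\Sigma$ a $(\Gamma, \Delta)$-coupling. Then there exist a homomorphism $\rho\colon \Delta\to \hat{\Gamma}$ with finite kernel and image of finite index, and a Borel map $\Phi\colon \Sigma\to \hat{\Gamma}$ such that
\[\Phi((\gamma, \delta)\sigma)=\rho(\delta)\Phi(\sigma)\gamma^{-1}\]
for any $\gamma\in \Gamma$, any $\delta\in \Delta$ and a.e.\ $\sigma\in \Sigma$. In particular, $\Gamma$ is ME superrigid.
\end{thm}

A finite index subgroup of $\hig\rtimes \Z/4\Z$ contains $\hig$, so the ME class of $\hig$ can be listed.

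\begin{cor}
A countable group is ME to $\hig$ if and only if its quotient by some finite normal subgroup is isomorphic to one of the subgroups $\hig$, $\hig\rtimes \Z/2\Z$ and $\hig\rtimes \Z/4\Z$ of $\hig\rtimes \Z/4\Z$. A torsion-free countable group which is ME to $\hig$ is isomorphic to $\hig$.
\end{cor}

Two ergodic actions are {\it virtually conjugate} if they are induced from actions of finite index subgroups which become conjugate after division by finite normal subgroups.

\begin{cor}\label{cor-oe}
Let $\Gamma$ be a Higman group and $\Delta$ a countable group. Let $\Gamma\curvearrowright Z$ and $\Delta\curvearrowright W$ be ergodic, essentially free and measure-preserving actions on standard probability spaces. If they are stably orbit equivalent, or if the factors $L^\infty(Z)\rtimes \Gamma$ and $L^\infty(W)\rtimes \Delta$ are isomorphic, then they are virtually conjugate.
\end{cor}

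One can also glue a single Baumslag-Solitar group to itself. For $q\geq 2$ we set
\[\bg(q)=\langle\, a, b\mid (bab^{-1})\,a\,(bab^{-1})^{-1}=a^q\,\rangle.\]
This is the HNN extension of the metabelian group $\bs(1, q)$ in which $b$ conjugates $a$ to $t$. The group $\bg(2)$, introduced in \cite{baumslag}, is called the Baumslag-Gersten group.

\begin{thm}\label{thm-bg}
Let $q\geq 2$, and let $\Delta$ be a countable group which is ME to $\bg(q)$. Then there exists a homomorphism $\Delta\to \bg(q)$ with finite kernel and image of finite index.
\end{thm}

To our knowledge, no infinite one-relator group was previously known to be ME superrigid.

We now describe the proofs and their debts. Each of our groups acts on an oriented graph with Baumslag-Solitar vertex stabilizers and cyclic edge stabilizers. Following the scheme of \cite{kida-mcg}, \cite{kida-ama} and \cite{hh}, we first show that a self-coupling gives a random automorphism of this graph. The tool is the argument of Adams \cite{adams}, in the form for commensurated subgroups given in \cite[Theorem 5.1]{kida-bs}. The idea of detecting vertex groups through their infinite intersections with each other comes from \cite{hh}. For four generators this is not enough. We use Martin's observation \cite{martin} that exponents grow rapidly along flats, by which he excludes subgroups isomorphic to $\Z^2$, to attach a canonical vertex or end to the possibly unbounded fixed trees that occur.

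Next we compare modular cocycles as in \cite{kida-bs}. At a vertex, the coboundary in Kida's theorem is given by the indices of the couplings of the outgoing edges. Each such edge is incoming at its other end, where the modular cocycle determines that index. The coboundary therefore vanishes. For Higman groups this finishes the proof, and it takes the place of the combinatorial rigidity theorems of \cite{hh}. For $\bg(q)$ we need in addition a scaling argument at each vertex, and we must undo twists such as the automorphism $a\mapsto a$, $b\mapsto ba$.

Inverting $x_i$ exchanges $p_i$ and $q_i$, so Theorem \ref{thm-hig} covers all positive exponents with $p_i\neq q_i$. Positivity is used in Section \ref{subsec-trees}, and relations with $p_iq_i<0$ are not treated. We make no claim on rigidity of actions of $\bg(q)$.

Section \ref{sec-groups} contains the geometry of the groups, and Section \ref{sec-coup} collects general facts on couplings. In Section \ref{sec-ell} we construct the random automorphism, and in Section \ref{sec-mod} we show that it preserves the modular cocycles exactly. Theorem \ref{thm-hig} and Corollary \ref{cor-oe} are proved in Section \ref{sec-hig}, and Theorem \ref{thm-bg} in Section \ref{sec-bg}.


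\section{Groups built from Baumslag-Solitar groups}\label{sec-groups}

\subsection{Vertex groups}

Let $B=\bs(p, q)$ with $1\leq p<q$. It acts on $\mathbb{Q}$ by $a(x)=x+1$ and $t(x)=(q/p)x$, and the slope of $g\in B$ is the value $\m(g)$ of the modular homomorphism. Any two conjugates of $\langle a\rangle$ are commensurable, and they meet the conjugates of $\langle t\rangle$ trivially.

The subgroup $\langle t\rangle$ is malnormal. Indeed, if $gt^ng^{-1}=t^{n'}$ with $n\neq 0$, then $n=n'$, and $g$ translates along the axis of $t$ in the Bass-Serre tree of $B$. Up to a power of $t$, it therefore lies in $\bigcap_{j\in \Z}t^j\langle a\rangle t^{-j}$. The action on $\mathbb{Q}$ shows that this intersection is trivial.

\subsection{The complex $X$}

From now on, $\Gamma$ is either a Higman group or $\bg(q)$.

If $\Gamma=\bg(q)$, put $t=bab^{-1}$ and $B=\langle a, t\rangle$. Let $X$ be the Bass-Serre tree with vertex set $\Gamma/B$ and edge set $\Gamma/\langle a\rangle$. The edge $g\langle a\rangle$ is oriented from $gB$ to $gb^{-1}B$.

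If $\Gamma$ is the Higman group (\ref{eq-hig}), it is the fundamental group of a square of groups with trivial face group, edge groups $\langle x_i\rangle$ and vertex groups $B_i=\langle x_i, x_{i+1}\rangle\simeq \bs(p_i, q_i)$. The local links are simple bipartite graphs. Hence the square of groups is developable, and its development $X$ is a complete ${\rm CAT}(0)$ square complex (see \cite[Theorem II.12.28]{bh} and \cite{martin}). The vertices of $X$ are the cosets $gB_i$, its edges are the cosets $g\langle x_i\rangle$, and its squares are the elements of $\Gamma$. We say that $gB_i$ and $g\langle x_i\rangle$ have {\it type} $i$, and orient $g\langle x_i\rangle$ from $gB_{i-1}$ to $gB_i$. The boundary of each square is then a directed $4$-cycle. Each component of the union of the edges of one type is a tree which is convex in $X$, because two edges of the same type never form a corner of a square.

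In both cases, let $V(X)$ be the set of vertices, and let $\aut(X)$ be the Polish group of automorphisms of the oriented $1$-skeleton. Stabilizers are denoted by subscripts. For $v\in V(X)$, let $\Out(v)$ and $\In(v)$ be the sets of edges with origin $v$ and with terminus $v$, respectively. Then $\Gamma_v$ is a group $B=\bs(p, q)$ with $1\leq p<q$, and
\[\Out(v)\simeq B/\langle a\rangle,\qquad \In(v)\simeq B/\langle t\rangle\]
as $B$-sets. We write $v\to w$ if there is an edge from $v$ to $w$. The {\it star} $\St(v)$ is the union of the edges in $\Out(v)$. It is convex.

Let $\m_v$ be the modular homomorphism of $\Gamma_v$. For $e, f\in \Out(v)$, we put
\[\dd(e, f)=\frac{[\Gamma_e:\Gamma_e\cap \Gamma_f]}{[\Gamma_f:\Gamma_e\cap \Gamma_f]}.\]
We have $\dd(e, f)\dd(f, f')=\dd(e, f')$, and $\dd(e, \gamma e)=\m_v(\gamma)$ for $\gamma\in \Gamma_v$.

A subset of a $\Gamma$-set is called {\it admissible} if each of its finite subsets is fixed pointwise by some non-trivial element of $\Gamma$.

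\begin{lem}\label{lem-x}
The following assertions hold:
\begin{enumerate}
\item All edges fixed by a non-trivial element of $\Gamma$ have the same origin. An admissible subset of $V(X)$ with at least two elements lies in a unique star.
\item If $v\neq w$, then $\Gamma_v\cap \Gamma_w$ is cyclic. The only $\Gamma_v$-invariant probability measure on $V(X)$ is the Dirac measure at $v$.
\item Suppose that $v\to w$, $v\to w'$ and $w\neq w'$. Let $c$ and $c'$ generate the stabilizers of an edge in $\Out(w)$ and an edge in $\Out(w')$, respectively. Then $c$ and $c'$ freely generate a free group.
\end{enumerate}
\end{lem}

\begin{proof}
The fixed set of a non-trivial element is convex and meets no open square, so it is a connected subgraph if it is non-empty. By the properties of $\langle t\rangle$ above, a fixed edge is the only fixed edge at its terminus. Hence all fixed edges have the same origin. The geodesic between two distinct vertices of $\St(u)$ consists of edges with origin $u$, so these two vertices determine $u$. This proves (1).

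If $\Gamma_v\cap \Gamma_w$ is non-trivial, then $v$ and $w$ lie in a star, and this group fixes the edges of the geodesic between them. It is thus cyclic. It follows that every $\Gamma_v$-orbit in $V(X)\setminus \{ v\}$ is infinite, which proves (2).

In (3), the path $w, v, w'$ lies in a tree invariant under $\Gamma_w$ and $\Gamma_{w'}$, namely $X$ itself or a component of the edges of one type. Each non-trivial power of $c$ fixes $w$ and moves the edge from $v$ to $w$, and likewise for $c'$ and $w'$. The ping-pong lemma applies.
\end{proof}

In particular, $\Gamma$ is a subgroup of $\aut(X)$. We define the {\it center} of a non-empty admissible subset $F$ of $V(X)$ to be its element if $|F|=1$, and the vertex $u$ with $F\subset \St(u)$ otherwise.

\subsection{The two trees of a Higman group}\label{subsec-trees}

In this subsection, $\Gamma$ is a Higman group. We use the basic properties of hyperplanes \cite{sageev}. Call the edges of odd type {\it vertical} and those of even type {\it horizontal}. The components of their unions are the {\it vertical trees} and the {\it horizontal trees}. A {\it row} is a hyperplane dual to vertical edges, and a {\it column} is a hyperplane dual to horizontal edges.

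Distinct rows are disjoint, so they are the edges of a dual tree $T_1$ whose vertices are the horizontal trees. Likewise the columns and the vertical trees form a tree $T_2$. The group $\Gamma$ acts on each $T_j$ without inversions and transitively on edges, and every vertex has infinite valence. In particular, $\Gamma$ preserves no vertex, end or pair of ends of $T_j$.

The two projections embed $X$ as a subcomplex of $T_1\times T_2$. The square $(H, K)$ belongs to $X$ exactly when the row $H$ crosses the column $K$. Each row projects isomorphically onto a subtree of $T_2$, and each vertical tree onto a subtree of $T_1$. We say that a vertical tree {\it carries} the ends of the latter subtree. Everything below also holds with $T_1$ and $T_2$ exchanged.

\begin{lem}\label{lem-gate}
There is a $\Gamma$-equivariant map $V(T_1)\times V(T_2)\to V(X)$. The stabilizer of a pair consisting of a row and a column is cyclic.
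\end{lem}

\begin{proof}
Let $Y$ be a horizontal tree and $Y'$ a vertical tree. The combinatorial nearest point projection to $Y$ is constant on the vertices of $Y'$, since a hyperplane separating two points of the image would cross both $Y$ and $Y'$. This gives the map. The stabilizer of a row and a column fixes both endpoints of the row in $T_1$ and a vertex of $T_2$. It therefore fixes vertices in two disjoint horizontal trees, and Lemma \ref{lem-x} (2) applies.
\end{proof}

If two distinct squares $Q, Q'\in \Gamma$ share an edge of type $i$, then $Q'=Qx_i^n$ for a non-zero integer $n$, which we call the {\it offset} from $Q$ to $Q'$. Four squares forming a $2\times 2$ grid around a vertex of type $i$ can be written as
\[Q,\qquad Qx_i^k,\qquad Qx_{i+1}^n,\qquad Qx_i^kx_{i+1}^{n'}=Qx_{i+1}^nx_i^{k'}.\]
The action of $B_i$ on $\mathbb{Q}$ gives
\begin{equation}\label{eq-grid}
k'=k,\qquad n=(q_i/p_i)^kn'.
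\end{equation}
We may choose $Q$ so that $k>0$. Then $n$ is divisible by the $k$-th power of the numerator of $q_i/p_i$ in lowest terms, and so
\begin{equation}\label{eq-growth}
|n|>|n'|,\qquad |n|\geq 2^k>k.
\end{equation}

Let $H$ and $H'$ be distinct rows which are adjacent in $T_1$ and cross a common column $K$. We write $H\succ H'$ if the offset from $(H, K)$ to $(H', K)$ is positive. This does not depend on $K$. Indeed, the columns crossing both rows form a subtree of $T_2$, and by (\ref{eq-grid}) the sign is the same for two adjacent columns.

\begin{lem}\label{lem-strip}
Let $U$ be a subtree of $T_1$ of diameter at least $3$ which is fixed pointwise by a non-trivial element $g\in \Gamma$. Then some column crosses all rows of $U$, and $U$ contains no geodesic path of three edges $H_-$, $H$, $H_+$ with $H\succ H_-$ and $H\succ H_+$.
\end{lem}

\begin{proof}
Suppose that $g$ fixes a vertex of $X$. It then fixes the nearest point on each row of $U$, and hence an edge dual to that row. By Lemma \ref{lem-x} (1), all rows of $U$ have a common endpoint in $T_1$, a contradiction. It follows from Lemma \ref{lem-gate} that $g$ is hyperbolic on $T_2$. Its axis $L$ lies in every non-empty $g$-invariant subtree, so each column of $L$ crosses each row of $U$.

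Suppose that $H_-$, $H$, $H_+$ is a path as in the statement. The product of this path with $L$ is a $g$-invariant strip in $X$. Consider the sides of the squares $(H, K)$ with $K$ in $L$. Each is shared by two squares of the strip, and we call the absolute value of their offset its {\it weight}. Since these sides form finitely many $\langle g\rangle$-orbits, one of them, say $f$, has maximal weight $k$.

Apply (\ref{eq-growth}) to the four squares of the strip around the terminus of $f$. One of the two edges perpendicular to $f$ at this vertex separates squares whose offset exceeds $k$ in absolute value. If $f$ is vertical, both of these edges are sides of squares in $H$. If $f$ is horizontal, the edge with the larger offset is the one dual to $H$, because $H\succ H_\pm$. In either case the maximality of $k$ is contradicted.
\end{proof}

An end of $T_1$ is called {\it descending} if it is represented by a ray $H_1, H_2, \ldots$ with $H_1\succ H_2\succ \cdots$.

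\begin{lem}\label{lem-root}
There is a $\Gamma$-equivariant Borel map which assigns to each non-empty admissible subtree $U$ of $T_1$ either a vertex or a descending end of $T_1$.
\end{lem}

\begin{proof}
Since there are no inversions, we can choose an endpoint of each edge equivariantly. If $U$ is bounded, we use its circumcenter.

Let $U$ be unbounded. By the first assertion of Lemma \ref{lem-strip}, any three rows of $U$ cross a common column. Hence $\succ$ is a total order on the edges of $U$ at each vertex. By the second assertion, each edge of $U$ is the least edge at one of its endpoints at least. Define a map from $V(U)$ to itself which moves a vertex along its least edge, and fixes it if there is no least edge. Of two adjacent vertices, one is sent to the other. Thus the forward orbits of all vertices have the same tail. This tail is a vertex, the pair of endpoints of an edge, or a ray. In the last case the ray is descending.
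\end{proof}

\begin{lem}\label{lem-desc}
A descending end of $T_1$ is not carried by two vertical trees at distance at least $2$ in $T_2$.
\end{lem}

\begin{proof}
Suppose that two such trees carry the end of a ray $H_1\succ H_2\succ\cdots$. For large $n$, the row $H_n$ meets both trees, and so crosses two fixed adjacent columns $K$, $K'$ which separate them. Let $r_n$ be the offset from $(H_n, K)$ to $(H_n, K')$. Consider the vertex at the middle of the grid formed by $H_n$, $H_{n+1}$, $K$ and $K'$. Its type is alternately odd and even. If it is odd, then $r_{n+1}=r_n$ by (\ref{eq-grid}). If it is even, then $|r_{n+1}|<|r_n|$ by (\ref{eq-growth}). No sequence of integers behaves in this way.
\end{proof}


\section{Couplings and sections}\label{sec-coup}

Sets and maps are Borel, and relations between them are understood up to null sets. Let $(\Sigma, m)$ be a coupling, $C$ a subgroup of one of the two groups, and $S\subset \Sigma$ a $C$-invariant set. We write $m(S/C)$ for the measure of a fundamental domain of $C$ in $S$, and $\int_{S/C}$ for the integral of a $C$-invariant function over it.

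\subsection{Furman's theorem}

Let $G$ be a group containing $\Gamma$, and let $\rho\colon \Delta\to G$ be a homomorphism. A map $\sigma\mapsto \Phi_\sigma$ from a $(\Gamma, \Delta)$-coupling into $G$ is {\it equivariant} if $\Phi_{(\gamma, \delta)\sigma}=\rho(\delta)\Phi_\sigma\gamma^{-1}$. For a $(\Gamma, \Gamma)$-coupling, also called a self-coupling, we take $\rho$ to be the inclusion. The next theorem originates in \cite{furman-mer} and is proved in this generality in \cite{bfs} (see also \cite[Theorem 4.2]{kida-bs}).

\begin{thm}\label{thm-furman}
Let $G$ be a Polish group containing $\Gamma$. Assume that each self-coupling of $\Gamma$ has an equivariant map into $G$, and that each probability measure on $G$ invariant under conjugation by $\Gamma$ is concentrated at the identity. Then for any countable group $\Delta$ and any $(\Gamma, \Delta)$-coupling $\Sigma$, there exist a homomorphism $\rho\colon \Delta\to G$ and an equivariant map $\Sigma\to G$.
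\end{thm}

The second assumption holds for every closed subgroup $G$ of $\aut(X)$ containing $\Gamma$. Indeed, the image of such a measure under $g\mapsto gv$ is $\Gamma_v$-invariant, and Lemma \ref{lem-x} (2) applies for each $v$. We also record a standard fact.

\begin{lem}\label{lem-index}
Let $\Sigma$ be a $(G_0, \Delta)$-coupling, where $G_0$ has finite index in a countable group $G$. Suppose that there is an equivariant map $\Sigma\to G$ for a homomorphism $\rho\colon \Delta\to G$. Then $\ker\rho$ is finite and $\rho(\Delta)$ has finite index. If $G=G_0$, then
\[m(\Sigma/\Delta)=\frac{[G:\rho(\Delta)]}{|\ker\rho|}\, m(\Sigma/G).\]
\end{lem}

\begin{proof}
Choose $g\in G$ whose fiber has measure $c>0$. We have $c\leq m(\Sigma/G_0)$, with equality if $G=G_0$. The fiber is invariant under $\ker\rho$, so this group is finite. All fibers over $gG_0$ have measure $c$, so each $\rho(\Delta)$-orbit meeting $gG_0$ contributes $c/|\ker\rho|$ to $m(\Sigma/\Delta)$. The assertions follow.
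\end{proof}

\subsection{Sections}

Until the end of Section \ref{sec-mod}, $(\Sigma, m)$ is a $(\Gamma, \Lambda)$-coupling, where $\Lambda$ is a second copy of $\Gamma$. For a subgroup $C$ of $\Gamma$ and a Borel $\Lambda$-space $Z$, a {\it $C$-section} with values in $Z$ is a map $\zeta$ from a $(C\times \Lambda)$-invariant subset of $\Sigma$ into $Z$ such that $\zeta((c, \lambda)\sigma)=\lambda\zeta(\sigma)$ for $c\in C$ and $\lambda\in \Lambda$.

\begin{lem}\label{lem-free}
If $C$ is infinite, then a $C$-section with values in a countable free $\Lambda$-set has null domain.
\end{lem}

\begin{proof}
Each level set has pairwise disjoint $\Lambda$-translates, so it has finite measure. It is $C$-invariant, and a $C$-invariant subset of $\Sigma$ has measure $0$ or $\infty$.
\end{proof}

For a countable tree $T$, let $\partial_2T$ be the space of subsets of $\partial T$ with one or two elements. We put
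\[Z_\infty=\begin{cases}\partial_2X & \textrm{if } \Gamma=\bg(q),\\ \partial_2T_1\times \partial_2T_2 & \textrm{if $\Gamma$ is a Higman group.}\end{cases}\]
The next lemma is a version of the usual argument with amenable boundary actions and recurrence (compare \cite{kida-mcg} and \cite{hh}).

\begin{lem}\label{lem-amen}
Suppose that $c, c'\in \Gamma$ freely generate a free group. Let $\zeta$ be a $\langle c\rangle$-section and $\zeta'$ a $\langle c'\rangle$-section, both with values in $Z_\infty$. Then the set on which both are defined and equal is null.
\end{lem}

\begin{proof}
Let $I$ be the set of edges of $X$ in the first case, and the set of pairs of a row and a column in the second. Stabilizers of points of $I$ are cyclic, by Lemma \ref{lem-gate} in the second case. To an end of a tree, assign the uniform measure on the first $n$ edges of the ray to it from a base vertex. Averaging over pairs of ends and taking products, we obtain maps $\nu_n\colon Z_\infty\to \prob(I)$ with $\Vert \lambda\nu_n(z)-\nu_n(\lambda z)\Vert_1\to 0$ for all $\lambda$ and $z$.

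Suppose that the set $\Sigma_0$ in the statement is not null. It is $\Lambda$-invariant. By Poincar\'e recurrence in $\Sigma/\Lambda$, the first return maps of $c$ and $c'$ to $\Sigma_0$ are defined a.e. They give an action of the free group $F_2$ on $\Sigma_0$ which commutes with $\Lambda$ and preserves $m$ and $\zeta$. At each point, a non-trivial reduced word acts as a non-trivial element of $\langle c, c'\rangle$. The action is thus free and has a fundamental domain, so $L^2(\Sigma_0)$ is a multiple of the regular representation of $F_2$.

For $\sigma$ in a fundamental domain of $\Lambda$ in $\Sigma_0$ and $i\in I$, put $f_n(\sigma, i)=\nu_n(\zeta(\sigma))(i)^{1/2}$. These are vectors of constant non-zero norm in $L^2((\Sigma_0\times I)/\Lambda)$, and they are asymptotically $F_2$-invariant by dominated convergence. This representation is a direct sum of representations $L^2(\Sigma_0/\Lambda_i)$. Each of them is weakly contained in $L^2(\Sigma_0)$, as one sees by spreading a vector over F\o lner sets of $\Lambda_i$. Hence $F_2$ is amenable, a contradiction.
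\end{proof}


\section{Ellipticity of vertex groups}\label{sec-ell}

The aim of this section is the following:

\begin{thm}\label{thm-aut}
There exists an equivariant map $\Phi\colon \Sigma\to \aut(X)$.
\end{thm}

For $v\in V(X)$, a {\it $v$-section} is a $C$-section for some non-trivial subgroup $C$ of some $\Gamma_e$ with $e\in \Out(v)$. Any two such subgroups are commensurable, so a finite tuple of $v$-sections is a $v$-section on the intersection of their domains. An element $\gamma\in \Gamma$ carries $v$-sections to $\gamma v$-sections. If $v\to w$, then every $\Gamma_w$-section is a $v$-section.

Let $I$ be a countable $\Lambda$-set. Take the essential union in $\Sigma\times I$ of the graphs of all $v$-sections with values in $I$. It is the union of countably many of them. Let $F_v^I(\sigma)\subset I$ be its fiber over $\sigma$. We have
\begin{equation}\label{eq-fix}
F_{\gamma v}^I((\gamma, \lambda)\sigma)=\lambda F_v^I(\sigma).
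\end{equation}
By Lemma \ref{lem-free}, applied to tuples of $v$-sections on the set where the tuple has trivial stabilizer, $F_v^I(\sigma)$ is admissible for a.e.\ $\sigma$. If $I$ is the vertex set of $X$ or of a tree $T$, we write $F_v^X$ or $F_v^T$. The set $F_v^T(\sigma)$ is convex, since the $k$-th vertex of the geodesic between two $v$-sections is a $v$-section. Let $N_v^T$ be the set of $\sigma$ for which it is empty. This set is $(\Gamma_v\times \Lambda)$-invariant.

The following lemma is the argument of \cite{adams} and \cite[Section 5]{kida-bs}.

\begin{lem}\label{lem-adams}
Let $\Lambda$ act without inversions on a countable tree $T$. Then there is a $\Gamma_v$-section $E_v^T\colon N_v^T\to \partial_2T$ such that every $v$-section $\eta$ with values in $\partial_2T$ satisfies $\eta\subset E_v^T$ wherever both are defined.
\end{lem}

\begin{proof}
The space $\bar{T}=V(T)\cup \partial T$ is compact and metrizable in the topology generated by half-trees. Let $\nu\in \prob(\bar{T})$ not be concentrated on one or two ends. Then $\nu$ determines a vertex in an equivariant way. If $\nu(V(T))>0$, use the circumcenter of the set of heaviest vertices. Otherwise, first push $\nu^3$, restricted to triples of distinct ends, forward to $V(T)$ by the median map. Consequently, on $N_v^T$, every $v$-section with values in $\prob(\bar{T})$ is concentrated on at most two ends.

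The $\Lambda$-equivariant maps $\Sigma\to \prob(\bar{T})$ form a non-empty weak* compact convex set. For $e\in \Out(v)$, the cyclic group $\Gamma_e$ has a fixed point in it. We thus obtain a $v$-section $\eta_0\colon N_v^T\to \partial_2T$. By considering uniform measures, we also see that on $N_v^T$ the union of finitely many $v$-sections with values in $\partial_2T$ has at most two points.

Choose such $v$-sections $\eta_1, \eta_2, \ldots$ so that the union of the sets $\{\eta_n\not\subset \eta_0\}$ is essentially maximal, and put $E_v^T=\bigcup_{n\geq 0}\eta_n$ on $N_v^T$. It has at most two points and contains every $v$-section. As the smallest map with the latter property, it is $\Gamma_v$-invariant.
\end{proof}

Let $\Phi_\sigma(v)$ be the center of $F_v^X(\sigma)$ whenever this set is non-empty. By (\ref{eq-fix}), the map $\sigma\mapsto \Phi_\sigma(v)$ is a $\Gamma_v$-section.

\begin{prop}\label{prop-ell}
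For any $v\in V(X)$, the set $F_v^X(\sigma)$ is non-empty for a.e.\ $\sigma$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma=\bg(q)$, and let $v\to w$. Since $\sigma\mapsto\Phi_\sigma(w)$ is a $v$-section defined outside $N_w^X$, we have $N_v^X\subset N_w^X$. On $N_v^X$, the set $E_w^X$ is one of the at most three non-empty subsets of $E_v^X$. If $N_v^X$ were not null, then among four such vertices $w$, two would have sections $E_w^X$ which agree on a non-null set. This contradicts Lemma \ref{lem-x} (3) and Lemma \ref{lem-amen}.

Now let $\Gamma$ be a Higman group. We replace the superscript $T_j$ by $j$. By Lemma \ref{lem-gate}, $\Phi_\sigma(v)$ is defined outside $N_v^1\cup N_v^2$, so it suffices to show that these two sets are null. Define a $\Gamma_v$-section $\zeta_v^j$ on all of $\Sigma$ as follows. On $N_v^j$ it is $E_v^j$. Elsewhere it is the vertex or descending end that Lemma \ref{lem-root} assigns to $F_v^j$. If $v\to w$, then $\zeta_w^j$ is a $v$-section, and hence
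\begin{equation}\label{eq-incl}
\zeta_w^j\in \partial_2T_j\quad \textrm{and}\quad \zeta_w^j\subset E_v^j\quad \textrm{on } N_v^j.
\end{equation}

\begin{claim}\label{claim-both}
The set $N_v^1\cap N_v^2$ is null.
\end{claim}

\begin{proof}
At a point of this set, (\ref{eq-incl}) leaves at most nine possible values in $Z_\infty$ for $(\zeta_w^1, \zeta_w^2)$. We take ten vertices $w$ with $v\to w$ and conclude as above.
\end{proof}

\begin{claim}\label{claim-prop}
If $v\to w$, then $N_v^1\subset N_w^1$.
\end{claim}

\begin{proof}
Put $S=N_v^1\setminus N_w^1$. On $S$, the section $\zeta_w^1$ is a descending end, by (\ref{eq-incl}). By Claim \ref{claim-both}, $S$ is covered by the domains of countably many $v$-sections $Y$ with values in $V(T_2)$. Regard the vertical tree $Y$ as a subtree of $T_1$. Where $\zeta_w^1$ is an end not carried by $Y$, the vertex of $Y$ nearest to that end is a $v$-section with values in $V(T_1)$. This happens almost nowhere on $N_v^1$. Thus on $S$, the end $\zeta_w^1$ is carried by some vertical tree.

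By Lemma \ref{lem-desc}, the vertical trees carrying a descending end, if there are any, form a vertex or an edge of $T_2$. Applying this to $\zeta_w^1$, we obtain a $\Gamma_w$-section with values in $V(T_2)$ whose domain contains $S$. Hence $S$ is disjoint from $N_w^2$ as well as from $N_w^1$, and $\Phi_\sigma(w)$ is defined on $S$. Its projection to $T_1$ is a $v$-section. Since $S\subset N_v^1$, the set $S$ is null.
\end{proof}

For $v\to w$, Claim \ref{claim-prop} and (\ref{eq-incl}) give $N_v^1\subset N_w^1$, and $E_w^1\subset E_v^1$ on $N_v^1$. Every edge of $X$ lies on a directed cycle, so both inclusions are equalities. Since $X$ is connected, $N_v^1$ and $E_v^1$ do not depend on $v$, and they are invariant under $\Gamma$. If $N_v^1$ were not null, the finite measure on $N_v^1/\Gamma$ would give a $\Lambda$-invariant probability measure on $\partial T_1$. By the first paragraph of the proof of Lemma \ref{lem-adams}, $\Lambda$ would preserve a vertex, an end or a pair of ends of $T_1$, which it does not. Thus $N_v^1$ is null, and by symmetry so is $N_v^2$.
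\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-aut}]
We now have maps $\Phi_\sigma\colon V(X)\to V(X)$ which satisfy $\Phi_{(\gamma, \lambda)\sigma}=\lambda\Phi_\sigma\gamma^{-1}$. Exchanging $\Gamma$ and $\Lambda$, we get maps $\Psi_\sigma$ with $\Psi_{(\gamma, \lambda)\sigma}=\gamma\Psi_\sigma\lambda^{-1}$. The map $\sigma\mapsto \Psi_\sigma\Phi_\sigma(v)$ descends to a $\Gamma_v$-equivariant map from the finite measure space $\Sigma/\Lambda$ into $V(X)$. By Lemma \ref{lem-x} (2), it equals $v$ a.e. By symmetry, $\Phi_\sigma$ and $\Psi_\sigma$ are mutually inverse.

If $v\to w$, then $\Phi_\sigma(v)$ and $\Phi_\sigma(w)$ are distinct elements of $F_v^X(\sigma)$. By the definition of the center, this set lies in $\St(\Phi_\sigma(v))$. Hence $\Phi_\sigma(v)\to \Phi_\sigma(w)$. The same holds for $\Psi_\sigma$, so $\Phi_\sigma$ belongs to $\aut(X)$.
\end{proof}


\section{The modular cocycles}\label{sec-mod}

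For two vertices or two edges $x$, $x'$ of $X$, put
\[\Sigma(x, x')=\{\,\sigma\in \Sigma\mid \Phi_\sigma x=x'\,\}.\]
This set is invariant under $\Gamma_x\times \Lambda_{x'}$. Its translates by distinct cosets of $\Gamma_x$ are disjoint, so $m(\Sigma(x, x')/\Gamma_x)$ is finite. Likewise $m(\Sigma(x, x')/\Lambda_{x'})$ is finite.

Let $e$ and $e'$ be edges. On the $\sigma$-algebra of $(\Gamma_e\times \Lambda_{e'})$-invariant subsets $S$ of $\Sigma(e, e')$, the finite measures $m(S/\Gamma_e)$ and $m(S/\Lambda_{e'})$ have the same null sets. There is thus an invariant positive function $s_e$ on $\Sigma(e, e')$ with
\[m(S/\Lambda_{e'})=\int_{S/\Gamma_e}s_e\, dm.\]
Letting $e'$ vary, we obtain a function $s_e$ on $\Sigma$ with $s_{\gamma e}((\gamma, \lambda)\sigma)=s_e(\sigma)$.

The next two lemmas are Kida's comparison of modular cocycles \cite[Sections 6 and 7]{kida-bs}, with the transfer function made explicit. They hold for amenable vertex groups too, because $\Phi$ already matches the edge groups.

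\begin{lem}\label{lem-scale}
For $e, f\in \Out(v)$, we have $s_f(\sigma)\,\dd(e, f)=s_e(\sigma)\,\dd(\Phi_\sigma e, \Phi_\sigma f)$ a.e.
\end{lem}

\begin{proof}
Fix edges $e'$, $f'$ with a common origin. Put $C=\Gamma_e\cap \Gamma_f$, $C'=\Lambda_{e'}\cap \Lambda_{f'}$, $n=[\Gamma_e:C]$ and $n'=[\Lambda_{e'}:C']$. Let $S$ be a $(C\times C')$-invariant subset of $\Sigma(e, e')\cap \Sigma(f, f')$. Let $u$ be the average of the translates of $1_S$ under the finite group $(\Gamma_e\times \Lambda_{e'})/(C\times C')$. This group preserves $m(\,\cdot\,/C)$ and $m(\,\cdot\,/C')$. Writing $\Omega=\Sigma(e, e')$, we have
\[m(S/C')=n'\int_{\Omega/\Lambda_{e'}}u\, dm=n'\int_{\Omega/\Gamma_e}us_e\, dm=\frac{n'}{n}\int_{S/C}s_e\, dm.\]
The same computation applies to $f$ and $f'$. Since $S$ is arbitrary,
\[s_e\,\frac{[\Lambda_{e'}:C']}{[\Gamma_e:C]}=s_f\,\frac{[\Lambda_{f'}:C']}{[\Gamma_f:C]}\]
on $\Sigma(e, e')\cap \Sigma(f, f')$. This is the assertion.
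\end{proof}

\begin{lem}\label{lem-theta}
For $w, w'\in V(X)$, there is a function $\theta\colon \Sigma(w, w')\to \R$ such that
\[\theta((\gamma, \lambda)\sigma)=\theta(\sigma)+\log\m_w(\gamma)-\log\m_{w'}(\lambda)\]
for any $\gamma\in \Gamma_w$ and any $\lambda\in \Lambda_{w'}$.
\end{lem}

\begin{proof}
Fix $f\in \Out(w)$ and $f'\in \Out(w')$, and put
\[\theta(\sigma)=\log s_f(\sigma)-\log\dd(f', \Phi_\sigma f).\]
Let $f_1=\gamma^{-1}f$. By Lemma \ref{lem-scale} and the properties of $\dd$, we have
\begin{align*}
s_f((\gamma, \lambda)\sigma)&=s_{f_1}(\sigma)=s_f(\sigma)\,\dd(\Phi_\sigma f, \Phi_\sigma f_1)\,\m_w(\gamma),\\
\dd(f', \Phi_{(\gamma, \lambda)\sigma}f)&=\dd(f', \Phi_\sigma f)\,\dd(\Phi_\sigma f, \Phi_\sigma f_1)\,\m_{w'}(\lambda).
\end{align*}
The lemma follows on taking the quotient.
\end{proof}

We now use the other end of each edge to remove the transfer function.

\begin{thm}\label{thm-exact}
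For a.e.\ $\sigma\in \Sigma$, any $v\in V(X)$ and any $e, f\in \Out(v)$, we have
\[\dd(\Phi_\sigma e, \Phi_\sigma f)=\dd(e, f).\]
\end{thm}

\begin{proof}
For an edge $e$ with terminus $w$, the group $\Gamma_e$ is conjugate to $\langle t\rangle$ in $\Gamma_w$. Hence $\log\m_w$ maps it isomorphically onto $\ell(e)\Z$, where $\ell(e)>0$ depends only on the $\Gamma$-orbit of $e$.

Let $e'$ be an edge with terminus $w'$, and let $S$ be a $(\Gamma_e\times \Lambda_{e'})$-invariant subset of $\Sigma(e, e')$. Let $\nu$ be the image of $m|_S$ under the function $\theta$ of Lemma \ref{lem-theta}. This measure on $\R$ is invariant under the translations by $\ell(e)$ and by $\ell(e')$. It gives mass $m(S/\Gamma_e)$ to $[0, \ell(e))$ and mass $m(S/\Lambda_{e'})$ to $[0, \ell(e'))$. Therefore
\[\frac{m(S/\Gamma_e)}{\ell(e)}=\lim_{r\to\infty}\frac{\nu([0, r))}{r}=\frac{m(S/\Lambda_{e'})}{\ell(e')}.\]
It follows that $s_e(\sigma)=\ell(\Phi_\sigma e)/\ell(e)$. Edges with a common origin lie in one orbit, so $s_e=s_f$ for $e, f\in \Out(v)$. Lemma \ref{lem-scale} gives the theorem.
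\end{proof}


\section{Rigidity of Higman groups}\label{sec-hig}

Let $\Gamma$ be a Higman group. The group $\hat{\Gamma}$ acts faithfully on $X$ with finite stabilizers of squares, so it is a discrete subgroup of $\aut(X)$.

\begin{proof}[Proof of Theorem \ref{thm-hig}]
By Theorem \ref{thm-furman} and Lemma \ref{lem-index}, it is enough to show that for a self-coupling, the map $\Phi$ of Theorem \ref{thm-aut} takes values in $\hat{\Gamma}$. By Theorem \ref{thm-exact}, it suffices to show that any $\varphi\in \aut(X)$ which preserves $\dd$ belongs to $\hat{\Gamma}$.

In a ${\rm CAT}(0)$ square complex, each embedded $4$-cycle bounds a unique square. Hence $\varphi$ permutes the set $\Gamma$ of squares. It preserves orientations and $X$ is connected, so it adds a constant $r\in \Z/4\Z$ to all types. Fix a square $Q$ and $i\in \Z/4\Z$. The squares containing the edge $Q\langle x_i\rangle$ are the $Qx_i^n$, so there is a bijection $k\colon \Z\to \Z$ with
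\[\varphi(Qx_i^n)=\varphi(Q)x_{i+r}^{k(n)}.\]
Let $f_n$ be the side of $Qx_i^n$ with origin $QB_i$. Then
\[(q_i/p_i)^n=\dd(f_0, f_n)=\dd(\varphi f_0, \varphi f_n)=(q_{i+r}/p_{i+r})^{k(n)}.\]
Thus $k(n)=nk(1)$ with $k(1)>0$, and $k(1)=1$ because $k$ is onto.

We have shown that $\varphi(Qx_i)=\varphi(Q)x_{i+r}$ for all $Q$ and $i$. The map $Q\mapsto \varphi(1)^{-1}\varphi(Q)$ is therefore an automorphism of $\Gamma$ sending $x_i$ to $x_{i+r}$. Hence $\varphi\in \hat{\Gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-oe}]
A stable orbit equivalence gives an ergodic $(\Gamma, \Delta)$-coupling $\Sigma$ such that $\Gamma\curvearrowright \Sigma/\Delta$ and $\Delta\curvearrowright \Sigma/\Gamma$ are the given actions \cite[Section 3]{furman-oer}. Take $\rho$ and $\Phi$ as in Theorem \ref{thm-hig}. After conjugating $\rho$ and translating $\Phi$, we may assume that $\Sigma_1=\Phi^{-1}(1)$ is not null. The group $\Delta_1=\rho^{-1}(\Gamma)$ acts on $\Sigma_1$ through $\delta\mapsto (\rho(\delta), \delta)$, and by ergodicity $\Sigma$ is induced from this action. Hence $W$ is induced from $\Delta_1\curvearrowright \Sigma_1$, and $Z$ is induced from $\rho(\Delta_1)\curvearrowright \Sigma_1/\ker\rho$. The actions are thus virtually conjugate.

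For the assertion on factors, we use Ioana's theorem \cite[Theorem 1.1]{ioana}. It concerns a group $\Gamma_1\ast_A\Gamma_2$ such that $[\Gamma_1:A]\geq 2$, $[\Gamma_2:A]\geq 3$, and finitely many conjugates of $A$ have finite intersection. It states that for any ergodic, essentially free and probability-measure-preserving action of such a group, the crossed product has a unique Cartan subalgebra up to unitary conjugacy.

The splitting of $\Gamma$ given by $T_1$ satisfies these assumptions. Indeed, the rows $H_-$, $H$, $H_+$ through the squares $x_2$, $1$, $x_4$ form a geodesic path with $H\succ H_\pm$, and its stabilizer is trivial by Lemma \ref{lem-strip}. An isomorphism of the factors therefore gives an orbit equivalence.
\end{proof}


\section{Rigidity of Baumslag-Gersten groups}\label{sec-bg}

Let $\Gamma=\bg(q)$, so that $X$ is a tree on whose vertices and edges $\Gamma$ acts transitively. For $v\in V(X)$, put $A_v=\ker\m_v\simeq \Z[1/q]$. We identify $\In(v)$ with $\Z[1/q]$, on which $\Gamma_v$ acts faithfully by the maps $x\mapsto q^kx+y$. The {\it height} of $e\in \Out(v)$ is the integer $\log_q\dd(e_0, e)$, where $e_0\in \Out(v)$ is a base edge with stabilizer $\Z<A_v$. The edges of height $k$ form one $A_v$-orbit, and each has stabilizer $q^k\Z$.

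We say that $\varphi\in \aut(X)$ is {\it standard at} $v$ if there is $\gamma\in \Gamma$ such that
\[\varphi e=\gamma e\quad \textrm{for all } e\in \In(v),\qquad \dd(\varphi e, \gamma e)=1\quad \textrm{for all } e\in \Out(v).\]
Such an element $\gamma$ is determined by the images of two edges in $\In(v)$, and we denote it by $\kappa(\varphi, v)$. The automorphisms which are standard at every vertex form a closed subgroup $G$ of $\aut(X)$ containing $\Gamma$. For $\varphi, \psi\in G$, we have
\[\kappa(\varphi\psi, v)=\kappa(\varphi, \psi v)\kappa(\psi, v).\]

\subsection{Reduction of a self-coupling}

\begin{prop}\label{prop-std}
For any self-coupling $\Sigma$ of $\Gamma$, the map $\Phi$ of Theorem \ref{thm-aut} takes values in $G$.
\end{prop}

\begin{proof}
By equivariance, it suffices to treat the vertex $v$ with $\Gamma_v=\langle a, t\rangle$. Write $a^y\in A_v$ for the translation by $y\in \Z[1/q]$. For $\sigma\in \Sigma(v, v)$, let $\varphi_\sigma$ be the permutation of $\In(v)=\Z[1/q]$ induced by $\Phi_\sigma$. By Theorem \ref{thm-exact}, $\Phi_\sigma$ shifts all heights in $\Out(v)$ by the same integer. Let $\Sigma_0\subset \Sigma(v, v)$ be the set where this integer is $0$, and put
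\[\Sigma_1=\{\,\sigma\in \Sigma_0\mid \varphi_\sigma(0)=0\,\}.\]
The set $\Sigma_1$ is a fundamental domain for $\Lambda$ in $\Sigma$, so it has finite measure. It is enough to show that $\varphi_\sigma$ is the identity for a.e.\ $\sigma\in \Sigma_1$.

The elements $a^{-1}$ and $t$ of $\Gamma$ induce measure-preserving automorphisms $U$ and $W$ of $\Sigma_1\simeq \Sigma/\Lambda$. They are given by $U^n\sigma=(a^{-n}, a^{-\varphi_\sigma(n)})\sigma$ and $W\sigma=(t, t)\sigma$, and we have
\begin{equation}\label{eq-uw}
\varphi_{U^n\sigma}(x)=\varphi_\sigma(x+n)-\varphi_\sigma(n),\qquad \varphi_{W\sigma}(x)=q\,\varphi_\sigma(x/q).
\end{equation}

Apply Lemma \ref{lem-theta} with both $w$ and $w'$ equal to the terminus of $e_0$, and divide by $\log\m_w(a)\neq 0$. We obtain a real function $\eta$ on $\Sigma(e_0, e_0)$ with
\begin{equation}\label{eq-eta}
\eta((a^n, a^y)\sigma)=\eta(\sigma)+n-y
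\end{equation}
for $n, y\in \Z$. For $\sigma\in \Sigma_0$, choose $y\in \Z[1/q]$ with $\Phi_\sigma e_0=a^ye_0$, and put $\eta(\sigma)=\eta((1, a^{-y})\sigma)-y$. This does not depend on the choice of $y$, and (\ref{eq-eta}) now holds on $\Sigma_0$ for all $n\in \Z$ and $y\in \Z[1/q]$. In particular, for $\sigma\in \Sigma_1$,
\[\varphi_\sigma(n)-n=\eta(U^n\sigma)-\eta(\sigma).\]

By (\ref{eq-uw}), the functions $\varphi_\sigma(q^k)-q^k$ and $q^k(\varphi_\sigma(1)-1)$ have the same distribution on $\Sigma_1$. For all $r>0$ and $k\geq 0$, we therefore have
\[m(\{\,\sigma\in \Sigma_1\mid q^k|\varphi_\sigma(1)-1|>2r\,\})\leq 2\,m(\{\,\sigma\in \Sigma_1\mid |\eta(\sigma)|>r\,\}).\]
Letting $k\to\infty$ and then $r\to\infty$, we get $\varphi_\sigma(1)=1$ a.e. The first equality in (\ref{eq-uw}) shows that $\varphi_\sigma$ is the identity on $\Z$, and the second that it is the identity on $\Z[1/q]$.
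\end{proof}

\subsection{A coupling with an arbitrary group}

\begin{proof}[Proof of Theorem \ref{thm-bg}]
Let $(\Sigma, m)$ be a $(\Gamma, \Delta)$-coupling, normalized by $m(\Sigma/\Gamma)=1$. Proposition \ref{prop-std} and Theorem \ref{thm-furman} give a homomorphism $\rho\colon \Delta\to G$ and an equivariant map $\Phi\colon \Sigma\to G$. Let $\Delta$ act on $X$ through $\rho$, and write $\kappa(\delta, v)$ for $\kappa(\rho(\delta), v)$. For each vertex $v$, we have a homomorphism
\[\rho_v=\kappa(\,\cdot\,, v)\colon \Delta_v\to \Gamma_v.\]
Let $J_v$ be its kernel. It fixes every edge in $\In(v)$.

For a vertex or an edge $x$, put $\Sigma_x=\{\,\sigma\mid \Phi_\sigma x=x\,\}$ and $n(x)=m(\Sigma_x/\Delta_x)$. By transitivity of $\Gamma$, we have $m(\Sigma_x/\Gamma_x)=1$. Partition $\Sigma$ according to the image under $\Phi_\sigma$ of a fixed vertex, and $\Sigma_v$ according to the image of a fixed edge in $\Out(v)$. Each piece is a $\Gamma$-translate of some $\Sigma_x$, and so
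\begin{equation}\label{eq-count}
m(\Sigma/\Delta)=\sum_{v\in \Delta\backslash V(X)}n(v),\qquad n(v)=\sum_{e\in \Delta_v\backslash \Out(v)}n(e).
\end{equation}
In particular, $\Sigma_x$ is a $(\Gamma_x, \Delta_x)$-coupling.

Let $e$ be an edge from $v$ to $w$. An element $\varphi\in G$ fixing $e$ satisfies $\kappa(\varphi, w)\in \Gamma_e$ and $\kappa(\varphi, v)\in A_v$. We have equivariant maps $\sigma\mapsto\kappa(\Phi_\sigma, v)$ from $\Sigma_v$ into $\Gamma_v$, and $\sigma\mapsto\kappa(\Phi_\sigma, w)$ from $\Sigma_e$ into $\Gamma_e$. By Lemma \ref{lem-index}, $J_v$ is finite and
\begin{equation}\label{eq-n}
n(v)=\frac{[\Gamma_v:\rho_v(\Delta_v)]}{|J_v|},\qquad n(e)=\frac{[\Gamma_e:\rho_w(\Delta_e)]}{|J_w|}.
\end{equation}

\begin{claim}\label{claim-agree}
For any edge $e$ from $v$ to $w$, we have $\rho_v=\rho_w$ on $\Delta_e$, and $J_v=J_w$.
\end{claim}

\begin{proof}
The map $\sigma\mapsto \kappa(\Phi_\sigma, v)\kappa(\Phi_\sigma, w)^{-1}$ from $\Sigma_e$ into the abelian group $A_v$ is $\Gamma_e$-invariant. It sends the measure on $\Sigma_e/\Gamma_e$ to a probability measure on $A_v$ which is invariant under translation by $\rho_v(\delta)\rho_w(\delta)^{-1}$ for any $\delta\in \Delta_e$. As $A_v$ is countable and torsion-free, these translations are trivial. This proves the first assertion, and it follows that $J_w<J_v$.

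The functions $\sigma\mapsto |J_{\Phi_\sigma w}|$ and $\sigma\mapsto |J_{\Phi_\sigma v}|$ descend to $\Sigma/\Delta$. They have the same distribution because $v$ and $w$ lie in one $\Gamma$-orbit, and the first is at most the second. They are thus equal a.e. Evaluating on the non-null set $\Sigma_e$, we get $J_v=J_w$.
\end{proof}

Hence $J=J_v$ does not depend on $v$, and it is the kernel of the action of $\Delta$ on $X$.

\begin{claim}\label{claim-beta}
There are height-preserving permutations $\beta_v$ of $\Out(v)$, for $v\in V(X)$, such that $\beta_{\delta v}(\delta e)=\kappa(\delta, v)\beta_v(e)$ for any $\delta\in \Delta$ and any $e\in \Out(v)$.
\end{claim}

\begin{proof}
It suffices to treat one vertex $v$ in each $\Delta$-orbit and elements $\delta\in \Delta_v$, since the formula then defines the other permutations. Put $P=\rho_v(\Delta_v)$. As $P$ has finite index in $\Gamma_v$, we have $\m_v(P)=q^{d\Z}$ and $P\cap A_v=r\Z[1/q]$ for positive integers $d$ and $r$ with $r$ prime to $q$. Thus $[\Gamma_v:P]=rd$, and $[\Gamma_e:P\cap \Gamma_e]=r$ for any $e\in \Out(v)$. By (\ref{eq-count}), (\ref{eq-n}) and Claim \ref{claim-agree},
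\[rd=\sum_{e\in \Delta_v\backslash \Out(v)}[\Gamma_e:\rho_v(\Delta_e)].\]
Each term is at least $r$. An element $\delta\in \Delta_v$ shifts heights by the same amount as $\rho_v(\delta)$, so there are at least $d$ terms. It follows that the $\Delta_v$-orbits in $\Out(v)$ are exactly the classes of heights modulo $d$, and that $\rho_v(\Delta_e)=P\cap \Gamma_e$ for every $e$.

The $P$-orbits are the same classes, because $r\Z[1/q]+q^k\Z=\Z[1/q]$ for all $k$. Choose edges $e_1, \ldots, e_d$ of heights $1, \ldots, d$, and put $\beta_v(\delta e_j)=\rho_v(\delta)e_j$ for $\delta\in \Delta_v$. This is a well-defined permutation with the required properties.
\end{proof}

It remains to assemble the local data, as in the covering theory of Bass \cite{bass}. For one edge $e$ in each $\Delta$-orbit, say from $v$ to $w$, choose $z_e\in A_v$ with $z_e\beta_v(e)=e$. Put
\[z_{\delta e}=\kappa(\delta, w)\,z_e\,\kappa(\delta, v)^{-1}\]
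for $\delta\in \Delta$. This is consistent, since for $\delta\in \Delta_e$ the element $\rho_v(\delta)=\rho_w(\delta)$ lies in the abelian group $A_v$. The displayed formula then holds for all edges. By Claim \ref{claim-beta}, any edge $e$ with origin $v$ satisfies $z_e\in \Gamma_v$ and $z_e\beta_v(e)=e$.

Since $X$ is a tree, there are elements $g_v\in \Gamma$ such that $g_v=g_wz_e$ for every edge $e$ from $v$ to $w$. Put $\psi(v)=g_vv$, and $\psi(e)=g_we=g_v\beta_v(e)$ for such an edge. Then $\psi$ is a morphism of the oriented tree $X$. It acts as $g_v$ on $\In(v)$ and as $g_v\beta_v$ on $\Out(v)$, so it is locally bijective and hence an automorphism.

For $\delta\in \Delta$, define
\[\pi(\delta)=g_{\delta v}\,\kappa(\delta, v)\,g_v^{-1}\in \Gamma.\]
By the formula for $z_{\delta e}$, the right hand side takes the same value at the two endpoints of any edge. It is therefore independent of $v$, and $\pi\colon \Delta\to \Gamma$ is a homomorphism. We have $\psi(\delta v)=\pi(\delta)\psi(v)$, so $\ker\pi$ is the finite group $J$. The stabilizer of $\psi(v)$ in $\pi(\Delta)$ is $g_v\rho_v(\Delta_v)g_v^{-1}$. By (\ref{eq-count}) and (\ref{eq-n}),
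\[[\Gamma:\pi(\Delta)]=\sum_{v\in \Delta\backslash V(X)}[\Gamma_v:\rho_v(\Delta_v)]=|J|\,m(\Sigma/\Delta)<\infty.\qedhere\]
\end{proof}


\end{document}
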